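\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hX}{\widehat{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{pg}[thm]{}
\numberwithin{equation}{thm}

\begin{document}

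\title{Three-dimensional singularities of tame Cohen-Macaulay type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete Cohen-Macaulay isolated singularity of dimension three over $\C$. We prove that $R$ has tame Cohen-Macaulay type if and only if the dual of its canonical module needs at most three generators and its blow-up has only singularities $w^2=f$ with $f=0$ a semi-log-canonical surface.
\end{abstract}

\maketitle

\section{Introduction}

How large the indecomposable modules over a local ring can be depends on which modules are allowed. Crabbe and Striuli \cite{CS} showed that depth at least two already forces indecomposable modules of arbitrarily large rank. They contrasted this with the maximal Cohen-Macaulay (MCM) modules, whose ranks may be bounded. The wider problem is to decide when the MCM modules, big ones included, can be classified. A ring is called \emph{tame} if the indecomposable MCM modules of each rank lie in finitely many one-parameter families. We count rings of finite type as tame.

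Drozd and Greuel determined the tame reduced curve singularities \cite{DG}. Log canonical surface singularities are tame \cite{Kahn,DGK}, and so are degenerate cusps \cite{BD}. Drozd, Greuel and Kashuba conjectured that there are no other tame normal surfaces, and the Gorenstein case is proved in \cite{FR}. In dimension three, Kn\"orrer's construction \cite{Kn} turns tame surfaces $f=0$ into tame hypersurfaces $w^2=f$, while hypersurfaces of multiplicity at least four are wild \cite{CL}. Beyond hypersurfaces, there are the two rings of finite type found by Auslander and Reiten \cite{AR}, and there are complete results on graded modules over reduced standard graded rings \cite{EH,FM,FP}. Among cones over smooth surfaces, only the two quartic scrolls are tame of infinite type in the graded sense. We know of no conjectural description of the tame local rings of dimension three. Our main result gives one for isolated singularities.

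\begin{thm}\label{main}
Let $R$ be a complete Cohen-Macaulay local $\C$-algebra of dimension three, with residue field $\C$ and an isolated singularity. Let $\omega$ be its canonical module, and set $V=\Hom_R(\omega,R)$ and $\hX=\Proj\Sym_R(V)$. The following are equivalent.
\begin{enumerate}
\item $R$ is tame.
\item $V$ is generated by three elements, and the completion of $\hX$ at each singular closed point has the form $\C[[w,x,y,z]]/(w^2-f(x,y,z))$, where the surface $f=0$ is semi-log-canonical.
\item There is a $J\in V$ such that $R/J\omega$ is a semi-log-canonical surface and every MCM $R$-module is a direct summand of a first syzygy, over $R$, of an MCM $R/J\omega$-module.
\end{enumerate}
\end{thm}

Condition (2) mentions only the ring, and it is easy to check; see \ref{examples}.

\begin{cor}\label{cor}
If $R$ is tame, then it is a rational singularity of multiplicity at most five, and this bound is attained. If $R$ is Gorenstein, then it is tame exactly when it is a hypersurface $w^2=f(x,y,z)$ with $f=0$ a Du Val, simple elliptic or cusp singularity. There are infinitely many tame rings of infinite type that are not Gorenstein.
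\end{cor}

When (2) fails we find an indecomposable module with at least two moduli. We do not construct a representation embedding of the modules over a free algebra.

To prove that (2) is necessary, we attach an MCM module to each arc on $\Spec R$ and compute when a deformation of the arc moves the module. This converts tameness into inequalities for discrepancies. The use of curves goes back to Artin and Verdier \cite{AV}, and the modules are MCM approximations \cite{AB}. To prove that (2) is sufficient, we lift MCM modules to $\hX$ with a resolution in the style of Beilinson, and take for $J$ a suitable Jacobian. That Jacobians annihilate extensions is a classical principle \cite{Wang}, and for $w^2=f$ condition (3) is Kn\"orrer's lemma with $J=w$.

\section{Preliminaries}

Throughout, $(R,\m)$ is as in Theorem \ref{main} and is not regular. Put $X=\Spec R$ and $U=X\setminus\{\m\}$. Modules are finitely generated and differentials are continuous. We identify $\omega$ with $H^0(U,\Omega^3_U)$, so that $1/s$ is a rational $3$-form for $0\neq s\in V$. Since $R$ is the completion of an algebraic singularity \cite{Artin}, resolution, Bertini and vanishing theorems are available; our reference is \cite{KM}.

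\begin{pg}[\textbf{Fields of definition}]\label{fields}
Write $R=\C[[x_1,\dots,x_n]]/I$. Let $k_0\subset\C$ be a countable algebraically closed field containing the coefficients of a set of generators of $I$. We enlarge $k_0$ whenever convenient, so that the auxiliary objects under discussion are defined over it. For a field $K\supseteq k_0$ let $R_K$ be the corresponding quotient of $K[[x_1,\dots,x_n]]$. A module is \emph{defined over $K$} if it is extended from $R_K$. If $K$ is algebraically closed, then indecomposable $R_K$-modules remain indecomposable over $R$. So direct summands of modules defined over $K$ are defined over $K$.

By Proposition \ref{tame}, $R$ is tame if and only if the following holds for some $k_0$, and hence for every larger one.
\begin{itemize}
\item[(T)] Every indecomposable MCM module is defined over an algebraically closed field of transcendence degree at most one over $k_0$.
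\end{itemize}
\end{pg}

\begin{pg}[\textbf{Semi-log-canonical surfaces}]\label{slc}
A Gorenstein surface germ $\Sigma$ is \emph{semi-log-canonical} (slc) if it is reduced and a generator of $\omega_\Sigma$ has at most simple poles on every resolution of its normalization. Such a surface has normal crossings in codimension one. If $\Sigma$ is reduced and not slc, then after further blow-ups there is a pole of order at least two along a curve lying over the closed point.

A Gorenstein slc germ is smooth, Du Val, of type $A_\infty$ or $D_\infty$, simple elliptic, a cusp or a degenerate cusp \cite[Theorem 4.21]{KSB}. In each case the indecomposable MCM modules have been classified: see \cite{AV} for Du Val points, \cite{BGS} for $A_\infty$ and $D_\infty$, and \cite{Kahn}, \cite{DGK}, \cite{BD} for the last three classes. Each module is built from discrete data and at most one point of an algebraic curve. Thus \emph{Gorenstein slc surfaces satisfy} (T).

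We also use adjunction and its inversion \cite{Kaw}. Let $S$ be a reduced divisor on a normal variety $Y$, let $B$ be an effective divisor with no component in $S$, and let $K_Y+S+B$ be Cartier. Then $(Y,S+B)$ is log canonical (lc) near $S$ if and only if the normalization of $S$ is lc with respect to the polar divisor of the residue of a generator of $\OO(K_Y+S+B)$.
\end{pg}

\begin{pg}[\textbf{Kodaira-Spencer classes}]
A derivation $\partial$ of $\C$ over $k_0$ acts on $R$ through the coefficients. For a module $M$, the rule $a(m,m')=(am,\,am'+\partial(a)m)$ makes $M\oplus M$ an extension of $M$ by $M$. Call its class $\xi_\partial(M)\in\Ext^1_R(M,M)$. The construction is an exact functor of $M$. Hence $\xi_\partial$ commutes with homomorphisms and anticommutes with classes in $\Ext^1$. It is $\C$-linear in $\partial$, and it vanishes if $M$ is defined over a field killed by $\partial$. So if (T) holds and $M$ is indecomposable MCM, all the classes $\xi_\partial(M)$ lie on one line.
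\end{pg}

\begin{lem}\label{test}
Assume \textup{(T)}. Let $M$ be MCM and $\varepsilon\in\End_R(M)$. If $\xi_{\partial'}(M)=\varepsilon\,\xi_\partial(M)$ and $\varepsilon^n\xi_\partial(M)=0$ for some $n$, then $\xi_{\partial'}(M)=0$.
\end{lem}

\begin{proof}
Write $M=\bigoplus M_i$ with $M_i$ indecomposable. Let $\xi_i,\xi_i'\in\Ext^1_R(M_i,M)$ be the restrictions of the two classes, so that $\xi_i'=\varepsilon\xi_i$. If $\xi_i=0$, then $\xi'_i=0$. Otherwise $\xi_i'=c\,\xi_i$ with $c\in\C$. Then $c^n\xi_i=\varepsilon^n\xi_i=0$, so $c=0$.
\end{proof}

\begin{pg}[\textbf{Arcs}]
By an \emph{arc} we mean a local $\C$-algebra map $\gamma\colon R\to P=\C[[t]]$ whose image has fraction field $\kappa=\C((t))$. Let $\p$ be its kernel; then $R_\p$ is regular of dimension two. For $f\in R_\p$ write $f(t)$ for its image in $\kappa$. The derivations $\gamma'=\frac{d}{dt}\circ\gamma$ and $\partial\gamma=\partial\circ\gamma-\gamma\circ\partial$ are tangent vectors along $\gamma$. Up to sign, $\xi_\partial(P)$ is the first order deformation of $P$ given by $\partial\gamma$.

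By duality, $\Ext^2_R(P,\omega)=P\,dt$ and the other $\Ext^i_R(P,\omega)$ vanish. Choose generators $e_1,\dots,e_r$ of the $R$-module $P$. They give exact sequences
\[
\beta\colon 0\to N\to R^r\to P\to0,\qquad
\alpha\colon 0\to\omega^r\to M_\gamma\xrightarrow{\ \pi\ }N\to0,
\]
where $\alpha$ is determined by $\alpha\beta=(e_1dt,\dots,e_rdt)\in\Ext^2_R(P,\omega^r)$. Then $\Ext^i_R(M_\gamma,\omega)=0$ for $i>0$, so $M_\gamma$ is MCM.
\end{pg}

\begin{prp}\label{arc}
Let $\gamma$ be an arc, let $s\in V$ generate $V_\p$, and put $\vol=1/s$.
\begin{enumerate}
\item[(a)] If $\xi_\partial(M_\gamma)=0$, then there are finitely many $f_i\in s^{-1}V$ and $A_i\in\C[[t,t']]$ such that
\begin{align}
\vol(\gamma',\partial\gamma,-)&=\textstyle\sum_i A_i(t,t)\,df_i\quad\text{along }\gamma,\label{form}\\
\textstyle\sum_i A_i(t,t')\bigl(f_i(t)-f_i(t')\bigr)&=0.\label{syz}
\end{align}
\item[(b)] If \textup{(T)} holds and $\partial'\gamma=t\cdot\partial\gamma$, then $\xi_{\partial'}(M_\gamma)=0$.
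\end{enumerate}
\end{prp}

\begin{proof}
(a) We have $\xi_\partial(N)\pi=\pi\xi_\partial(M_\gamma)=0$. Hence $\xi_\partial(N)=\varphi\alpha$ for a map $\varphi\colon\omega^r\to N$, and
\[
\varphi\alpha\beta=-\beta\,\xi_\partial(P)\quad\text{in }\Ext^2_R(P,N).
\]
As a map to $R^r$, $\varphi$ is a matrix $(sf_{jl})$ with entries in $V$. Since it lands in $N$,
\begin{equation}\label{rows}
\textstyle\sum_j e_j(t)f_{jl}(t)=0\quad\text{for all }l.
\end{equation}

Localize at $\p$, and let $\mathfrak n=(\p R_\p/\p^2R_\p)^*$ be the normal space. The Koszul complex identifies $\Ext^2(\kappa,N_\p)$ with $(N_\p\otimes\kappa)\otimes\wedge^2\mathfrak n$. The kernel of $N_\p\otimes\kappa\to\kappa^r$ is $\p R_\p^r/\p N_\p$, which we identify with $\mathfrak n^*$ by $(g_j)\mapsto\sum_j e_j\,dg_j$. The map induced by $\beta$ on $\Ext^1(\kappa,\kappa)=\mathfrak n=\mathfrak n^*\otimes\wedge^2\mathfrak n$ is, up to sign, the inclusion of this kernel.

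In $\Ext^2(\kappa,\omega_\p)=\omega_\p\otimes\wedge^2\mathfrak n$ we have $dt=\pm\vol\otimes\nu$, where $\nu$ is the normal bivector with $\vol(\gamma'\wedge\nu)=1$. Choose lifts $\tilde e_l\in R_\p$ of the $e_l$ and put $g_j=\sum_l\tilde e_lf_{jl}$. Then $\varphi\alpha\beta=\pm(g_j)\otimes\nu$. Comparing with $\beta\,\xi_\partial(P)$ gives $g_j\in\p R_\p$, that is,
\begin{equation}\label{cols}
\textstyle\sum_l e_l(t)f_{jl}(t)=0\quad\text{for all }j.
\end{equation}
It also gives $\vol(\gamma',\partial\gamma,-)=\pm\sum_je_j\,dg_j$. By \eqref{rows} the terms involving $d\tilde e_l$ cancel, and this sum is $\sum_{j,l}e_je_l\,df_{jl}$. Take $A_{jl}=\pm e_j(t)e_l(t')$. Then \eqref{form} holds, and \eqref{syz} follows from \eqref{rows} and \eqref{cols}.

(b) Multiplication by $t$ on $P$ lifts to $N$. It then lifts to an endomorphism $\varepsilon$ of $M_\gamma$, since $\Ext^1_R(M_\gamma,\omega)=0$. The maps
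\[
\Ext^1_R(P,P)\to\Ext^2_R(P,N)\xleftarrow{\ \cong\ }\Ext^1_R(N,N)\to\Ext^1_R(M_\gamma,N)\hookleftarrow\Ext^1_R(M_\gamma,M_\gamma)
\]
match the classes $\xi_\partial$, up to a fixed sign, and match the left actions of $t$ and $\varepsilon$. So $\xi_{\partial'}(P)=t\,\xi_\partial(P)$ gives $\xi_{\partial'}(M_\gamma)=\varepsilon\,\xi_\partial(M_\gamma)$. Some $\m^c$ kills $\Ext^1_R(M_\gamma,M_\gamma)$, and $t^n\in\gamma(\m^c)$ for large $n$. Hence $\varepsilon^n\xi_\partial(M_\gamma)=0$, and Lemma \ref{test} applies.
\end{proof}

We turn to the scheme $\hX$. When $V$ is generated by three elements, we take a minimal set of generators and pad it with zeros to get $s_0,s_1,s_2$. This embeds $\hX$ in $X\times\PP^2$. The map $\hX\to X$ is an isomorphism over $U$. Its closed fibre $E$ is a linear subspace of $\PP^2$, with ideal sheaf $\cI=\m\OO_{\hX}$.

\begin{prp}\label{blowup}
Suppose that $V$ is generated by three elements.
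\begin{enumerate}
\item[(a)] The scheme $\hX$ is integral and Gorenstein, with $\omega_{\hX}=\OO(-1)$. Moreover $R\Gamma(\OO_{\hX})=R$, $H^0(\OO(-1))=\omega$ and $H^0(\OO(1))=V$.
\item[(b)] Let $J\in V$. Suppose that for every MCM sheaf $\cA$ on $\hX$ the map $J\colon\cA\to\cA(1)$ factors, in the derived category, through a perfect complex. Then for every MCM module $M$ the map $J\colon M\to\Hom_R(\omega,M)$ factors through a free module.
\end{enumerate}
\end{prp}

\begin{proof}
The bundle $\mathcal E=\ker(\OO_U^3\to V|_U)$ has rank two and determinant $\omega$. The graph of $U\to\PP^2$ is the zero scheme of a regular section of $\mathcal E^*(1)$. Let $M$ be MCM. Tensor the Koszul complex of this section with $M\otimes V$, push it forward to $X\times\PP^2$, and take the cokernel at the right end. We get an exact sequence
\begin{equation}\label{res}
0\to M\otimes\OO(-2)\to M'\otimes\OO(-1)\to M''\otimes\OO\to\cF\to0.
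\end{equation}
Here $M'=H^0(U,M\otimes V\otimes\mathcal E)$ and $M''=\Hom_R(\omega,M)$ have depth at least two. At a point of $\{\m\}\times\PP^2$ of codimension $3+j$, the depth lemma shows that $\cF$ has depth at least $1+j$. So $\cF$ is an MCM sheaf on the closure of the graph. Put $\cA=\cF(-1)$. From \eqref{res},
\begin{equation}\label{coh}
R\Gamma(\cA(1))=M'',\qquad R\Gamma(\cA)=M,\qquad H^2(\cA(-1))=0.
\end{equation}
In particular $\cF$ is $0$-regular in the sense of Castelnuovo and Mumford.

(a) For $M=\omega$ we have $M''=R$, and $M'$ is the module of relations on the $s_i$, which is MCM. Thus $\cF=\OO_{\hX}$, and $\hX$ is the closure of the graph and is Cohen-Macaulay. Dualizing \eqref{res} into $\omega\otimes\OO(-3)$ presents $\omega_{\hX}$ as a quotient of $\OO_{\hX}(-1)$, so the two are isomorphic. The rest follows from \eqref{coh} and restriction to $U$.

(b) Grothendieck duality gives $\Ext^i(\cA,\OO(-i))=\Ext^i_R(R\Gamma(\cA(i-1)),\omega)$. By \eqref{coh} this vanishes for $i=1$ and $i=2$. For $i\geq3$ the left side is $H^i(\cA^*(-i))=0$, as $\cA$ is MCM.

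Put $\cK_0=\cF$. Both $\cF$ and $\OO_{\hX}$ are $0$-regular. Evaluating generators of the modules of global sections, we obtain inductively $i$-regular sheaves $\cK_i$ and exact sequences
\[
0\to\cK_{i+1}\to\OO(-i)^{b_i}\to\cK_i\to0.
\]
By the vanishing above, the connecting maps $\Ext^i(\cA,\cK_i)\to\Ext^{i+1}(\cA,\cK_{i+1})$ are injective for $i\geq1$. The image of $J\in\Hom(\cA,\cK_0)$ in $\Ext^i(\cA,\cK_i)$ is zero for large $i$, because $J$ factors through a perfect complex. So it is zero for $i=1$, and $J$ lifts to $\OO^{b_0}$. Now take global sections.
\end{proof}

\begin{pg}[\textbf{Jacobians}]\label{jac}
Suppose that $V$ is generated by three elements and that $\hX$ is normal with hypersurface singularities. Let $\mathsf w$ generate $\Omega^2_{\PP^2}(3)$. Consider the following $3$-forms on $\hX$ with values in $\OO(2)$:
\[
\mu\wedge dx_i\wedge dx_j,\qquad q\,dx_i\wedge dx_j\wedge dx_k,\qquad J_\varpi=\mathsf w\wedge d\varpi.
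\]
Here $\mu\in H^0(\Omega^1_{\PP^2}(2))$, $q\in H^0(\OO_{\PP^2}(2))$ and $\varpi\in\omega=H^0(\OO(-1))$. The last form is well defined because $\mathsf w$ kills the differentials of functions on $\PP^2$. These forms generate a submodule $\mathfrak J$ of $H^0(\omega_{\hX}(2))=V$.
\end{pg}

\begin{prp}\label{summand}
In the situation of \ref{jac}, let $0\neq J\in\mathfrak J$. Then every MCM $R$-module is a direct summand of a first syzygy of an MCM $R/J\omega$-module.
\end{prp}

\begin{proof}
Only finitely many elements $\varpi_1,\dots,\varpi_c$ are involved in $J$. They embed $\hX$ in the total space $W$ of $\OO(-1)^c$ over $\Spec\C[[x_1,\dots,x_n]]\times\PP^2$. The embedding is regular, and $J$ comes from a section of $\Omega^3_W(2)|_{\hX}$. By Lemma \ref{atiyah} and Proposition \ref{blowup}(b), the injective map $J\colon M\to M''=\Hom_R(\omega,M)$ lifts to a free cover $F\to M''$.

The cokernel $L$ of $J$ is killed by $J\omega$ and has depth two, so it is MCM over $R/J\omega$. The kernel of $F\to L$ is the preimage of $JM$ in $F$. It maps onto $JM\cong M$, and the lift splits this map.
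\end{proof}

\section{Main Results}

We first turn tameness into a statement about discrepancies. Let $\widetilde X\to X$ be a resolution, which is an isomorphism over $U$ and on which $V$ generates a line bundle. For an exceptional prime divisor $\Gamma$, choose $s\in V$ generating this line bundle at the generic point of $\Gamma$. Let $\sigma(\Gamma)$ be the order of the pole of $1/s$ along $\Gamma$.

\begin{lem}\label{disc}
If $R$ is tame, then $\sigma(\Gamma)\leq0$. If moreover all functions in $s^{-1}V$ are constant on $\Gamma$, then $\sigma(\Gamma)<0$.
\end{lem}

\begin{proof}
We may assume that all data are defined over $k_0$. Choose \'etale coordinates $\tau,p,q$ over $k_0$ at the generic point of $\Gamma=\{\tau=0\}$. There $\vol=1/s$ is a unit times $\tau^{-\sigma}d\tau\,dp\,dq$, with $\sigma=\sigma(\Gamma)$. Take $p_0,q_0,q_1\in\C$ algebraically independent over $k_0$, and let $\gamma$ be an arc with
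\[
\tau=t^2,\qquad p=p_0+t,\qquad q=q_0+q_1t.
\]
Extend $\partial/\partial q_0$ and $\partial/\partial q_1$ to derivations $\partial$ and $\partial'$ of $\C$. Then $\partial\gamma=\partial_q$ and $\partial'\gamma=t\,\partial_q$. By Proposition \ref{arc}, there are $A_i$ and $f_i$ satisfying \eqref{syz} with
\[
\textstyle\sum_i A_i(t,t)\,df_i=\vol(\gamma',t\partial_q,-)=(\text{unit})\cdot t^{1-2\sigma}(d\tau-2t\,dp).
\]
The $f_i$ are regular at the centre of the arc, so $\sigma\leq0$.

Suppose that $\sigma=0$ and $f_i=c_i+\tau g_i$, with $c_i\in\C$ and $g_i$ regular. Let $\delta=\partial_p+q_1\partial_q$. Evaluate the last display on $\delta$ and compare the coefficients of $t^2$. This gives $\sum_iA_i(0,0)\,(\delta g_i)(0)\neq0$. But if we put $t'=-t$ in \eqref{syz}, the coefficient of $t^3$ shows that this sum is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, $(1)\Rightarrow(2)$]
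We first bound the number of generators of $V$, and we may assume that $R$ is not Gorenstein. Let $s\in V$ be general and $D=\Spec R/s\omega$. This surface is Gorenstein, and its dualizing sheaf is generated by the residue of $1/s$. By Bertini, $D$ is normal and its strict transform $\widetilde D\subset\widetilde X$ is smooth. By Lemma \ref{disc}, the only pole of $1/s$ on $\widetilde X$ is the simple pole along $\widetilde D$. So the residue is regular on $\widetilde D$. Hence $D$ is smooth or Du Val, and it has multiplicity at most two. The module $V/Rs$ has depth two and rank one over $R/s\omega$, so it needs at most two generators. Therefore $V$ needs at most three.

By Proposition \ref{blowup}, $\hX$ is Gorenstein, and $\omega_{\hX}$ is locally generated by forms $1/s$. If $\hX$ were not normal, such a generator would have a pole along the conductor on the normalization, contrary to Lemma \ref{disc}. The same lemma now says that $\hX$ has canonical singularities and that no crepant divisor is contracted to a point of $\hX$. By Reid's theorem \cite[\S5.3]{KM}, every singular point of $\hX$ is compound Du Val, and so is a hypersurface double point.

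Let $y$ be such a point. Write the complete local ring as $\C[[w,z_1,z_2,z_3]]/(w^2-f(z))$ by Weierstrass preparation in a general direction. The ramification locus $\Sigma=\{w=0\}$ is cut out by a general partial derivative of the equation. It is reduced and has no component in $E$, because $\hX$ is normal.

Suppose that $\Sigma$ is not slc. On a resolution of its normalization there is a curve $\{\tau=0\}$ over $y$, along which a generator $\vol_\Sigma$ of $\omega_\Sigma$ is a unit times $\tau^{-\sigma}d\tau\,dq$ with $\sigma\geq2$. Let everything be defined over $k_0$, and take $q_0,q_1$ algebraically independent over $k_0$. The arc $\tau=t$, $q=q_0+q_1t$ on $\Sigma$ gives an arc $\gamma$ on $X$. As before, $\partial\gamma=\partial_q$ and $\partial'\gamma=t\,\partial_q$.

Choose $s$ generating $\OO(1)$ at $y$. Along $\Sigma$, the form $\vol=1/s$ is a unit times $dw\wedge\vol_\Sigma$. Since $\partial_w(w^2-f)=2w$, the operator $\partial_w$ is a derivation from the complete local ring at $y$ to $\OO_\Sigma$. Evaluate \eqref{form} for $\partial'$ on $\partial_w$. The right side lies in $\C[[t]]$, while the left side is a unit times $t^{1-\sigma}$. This contradiction shows that $\Sigma$ is slc.
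\end{proof}

For the converse we assume (2) and look for $J\in\mathfrak J$ defining an slc surface. At a singular point of $\hX$, the pair $(\hX,\{w=0\})$ is lc by \ref{slc}. The Cartier divisor $w=0$ contains the singular locus, so $\hX$ is canonical. At the generic point of a singular curve, $\hX$ has an $A_1$-singularity, because $f=0$ has normal crossings there.

\begin{pg}[\textbf{The exceptional plane}]\label{plane}
Assume (2), and assume that $V$ needs three generators, so that $E=\PP^2$. At a closed point, the completion of $\hX$ is $\C[[p,q,u,v]]/(F)$, where $p,q$ are coordinates on $\PP^2$ and $\cI=(u,v)$. Write
\[
F=Q\,(au+bv)+F_2(u,v)+(\text{higher order terms in }u,v).
\]
Here $Q,a,b$ and the coefficients of the quadratic form $F_2$ lie in $\C[[p,q]]$, and $a,b$ are coprime. The linear term is nonzero because $\hX$ is normal. It follows that $\cC=\cI/\cI^2$ fits into an exact sequence
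\[
0\to\cT\to\cC\to I_Z(d)\to0.
\]
The torsion sheaf $\cT$ is a line bundle on a plane curve $Q$, locally generated by $au+bv$. The finite scheme $Z$ is locally defined by $a=b=0$, and the right-hand map is $u\mapsto b$, $v\mapsto-a$. Adjunction gives $c_1(\cC)=2$, so $\deg Q=2-d$. Since $\cI=\m\OO_{\hX}$, the sheaf $I_Z(d)$ is globally generated. Hence $d\in\{0,1,2\}$.

Let $\cI^{(2)}\subseteq\cI$ be the preimage of $\cT$. At the generic point of $E$, its sections vanish to order two and have leading coefficients in $\OO(2d)$. Multiplying the leading coefficient by the equation of $Q$ defines a map $\lambda\colon\cI^{(2)}\to I_Z^2(d+2)$. Indeed, the relation $F=0$ gives the local formula
\[
\lambda\bigl(c\,(au+bv)+g_2(u,v)+\cdots\bigr)=-c\,F_2(b,-a)+Q\,g_2(b,-a).
\]
This induces a map $h\colon\cT\to\OO_Q(d+2)$. The transversal singularities of $\hX$ along $Q$ are of type $A_1$. This means that $Q$ is reduced and that $F_2(b,-a)$ vanishes on no component of $Q$. So $h$ is injective. Let $\ell(h)$ be the length of its cokernel, and $\ell(Z)$ the length of $Z$.
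\end{pg}

\begin{lem}\label{mult}
In the situation of \ref{plane}:
\begin{enumerate}
\item[(a)] the multiplicity of $R$ is $e(R)=4+2d-d^2-\ell(Z)-\ell(h)$;
\item[(b)] the map $\omega=H^0(\cI(-1))\to H^0(\cC(-1))$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho\colon Y\to\hX$ be the blow-up of $\cI$, and put $\mathcal L=\m\OO_Y$. Locally $Y$ is the strict transform of $F=0$ in the blow-up of the ideal $(u,v)$, along which $F$ has order one. So $Y$ is Gorenstein, $\omega_Y=\rho^*\omega_{\hX}$, $\rho_*\mathcal L^2=\cI^2$, and the exceptional divisor is $\PP(\cC)$.

(a) The multiplicity is the degree of $\mathcal L$ on $\PP(\cC)$. As a cycle, $\PP(\cC)$ is the sum of $\PP(I_Z(d))$ and $\PP(\cC|_Q)$. The first has degree $d^2-\ell(Z)$, since $Z$ is locally a complete intersection. The second has degree
\[
\deg\cC|_Q=\deg\cT+d\deg Q=(2d+2)(2-d)-\ell(h).
\]
Adding the two gives the formula.

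(b) We have $\omega=H^0(\cI(-1))$ because $\OO_E(-1)$ has no sections. As $\rho$ is crepant and $\hX$ is canonical, $Y$ is normal and canonical. The bundle $\mathcal L$ is globally generated, so Kawamata-Viehweg vanishing gives $H^1(Y,\omega_Y\otimes\mathcal L^2)=0$. Hence $H^1(\hX,\cI^2(-1))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, $(2)\Rightarrow(3)$]
For $0\ne J\in V$ let $\widehat\Sigma$ be its divisor on $\hX$, and let $\Sigma=\Spec R/J\omega$. The form $1/J$ trivializes both $K_{\hX}+\widehat\Sigma$ and $K_X+\Sigma$. So if $(\hX,\widehat\Sigma)$ is lc, then $(X,\Sigma)$ is lc, and the Gorenstein surface $\Sigma$ is slc. By Proposition \ref{summand}, it is enough to find $J\in\mathfrak J$ with $(\hX,\widehat\Sigma)$ lc.

\emph{Case 1: $V$ needs at most two generators, or $\omega$ generates $\cI(-1)$.} We claim that the forms in \ref{jac} generate $\Omega^3_{\hX}(2)$. The sheaves $\Omega^1_{\PP^2}(2)$ and $\OO(2)$ are globally generated. So the only local generators that could be missing are the forms $dp\wedge dq\wedge dx_i$. These vanish if $\hX\subseteq X\times\PP^1$. If $\omega$ generates $\cI(-1)$, then $dx_i$ is a combination of $dp$, $dq$ and forms $d\varpi$. This proves the claim.

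Therefore the base ideal of $\mathfrak J$ on $\hX$ is the Jacobian ideal. It is the unit ideal at smooth points, and it contains $w$ at singular points. So $\hX$ is lc with respect to this ideal. By Bertini on a log resolution, a general $J\in\mathfrak J$ gives an lc pair.

From now on $V$ needs three generators. Then $R$ is not Gorenstein, so $e(R)\geq3$, and we apply Lemma \ref{mult}.
\begin{itemize}
\item If $d=2$, then $Q$ is empty and $\ell(Z)\leq1$. So $\cC(-1)=I_Z(1)$ is globally generated.
\item If $d=1$ and $Z$ is empty, then $Q$ is a line and $\deg\cT=3-\ell(h)\geq1$. So $\cC(-1)$ is an extension of $\OO$ by $\OO_Q(j)$ with $j\geq0$, and it is globally generated.
\end{itemize}
In both situations, Lemma \ref{mult}(b) and Nakayama's lemma put us in Case 1. Since $I_Z(d)$ is globally generated, only the following possibilities remain.

\emph{Case 2: $d=0$ and $Z$ is empty, or $d=1$ and $Z$ is a reduced point.} Lemma \ref{mult}(a) gives $\ell(h)\leq1$. So $h$ vanishes at no more than one point, which is a smooth point of $Q$. When $d=1$ the point $Z$ is not on $Q$, since otherwise $h$ would vanish there to order at least two.

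By Lemma \ref{mult}(b), a general section of $\cT(-1)$ lifts to some $\varpi\in H^0(\cI^{(2)}(-1))$. Put $G=\lambda(\varpi)\in H^0(I_Z^2(d+1))$. The restriction of $G$ to $Q$ is a general form of degree $d+1$ vanishing on the zero scheme of $h$. Hence $G=0$ meets $Q$ transversally at smooth points. If $d=0$, then $G$ is a line and $Q$ is a reduced conic. If $d=1$, then $Q$ is a line and $G$ is a pair of distinct lines through $Z$. In both cases the cubic $QG=0$ has only nodes.

Take $J=J_\varpi$. In the notation of \ref{plane}, let $\tau$ be a normal coordinate at the generic point of $E$, with $u=b\tau$ and $v=-a\tau$ to first order. To leading order in $\tau$, we have $\varpi=(G/Q)\tau^2$, and the local generator $dp\,dq\,dv/F_u$ of $\omega_{\hX}$ is $-dp\,dq\,d\tau/Q$. So the local equation of $\widehat\Sigma$ is a unit times $G\tau$, to leading order. Thus $E$ has multiplicity one in $\widehat\Sigma$, and the residue of $1/J$ along $E$ is a unit times $dp\,dq/(QG)$. Its polar divisor is the nodal cubic, so $(\hX,\widehat\Sigma)$ is lc near $E$ by \ref{slc}. All closed points of $\hX$ lie on $E$, so the pair is lc.
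\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, $(3)\Rightarrow(1)$]
Choose $k_0$ so that $J$ is defined over it and $R/J\omega$ satisfies (T), as we may by \ref{slc}. Let $M$ be an indecomposable nonfree MCM module. By (3) and the Krull-Schmidt theorem, $M$ is a summand of the syzygy of an indecomposable MCM $R/J\omega$-module $L$. If $L$ is defined over an algebraically closed field $K$, then so are its syzygy and $M$. Hence $R$ satisfies (T).
\end{proof}

\begin{pg}[\textbf{Examples}]\label{examples}
We first note that if (2) holds and $\hX$ is singular along a curve, then $R$ has uncountably many indecomposable MCM modules. Otherwise all of them would be defined over one field $k_0$. Let $\Gamma=\{\tau=0\}$ be the crepant divisor over the curve. Choose coordinates with $q$ pulled back from the curve, so that $\partial_pf\in(\tau)$ for every function $f$ on $\hX$. For a generic arc $(\tau,p,q)=(t,p_0,q_0)$ and $\partial=\partial/\partial q_0$, the left side of \eqref{form} takes a unit value on $\partial_p$, and the right side does not. So $\xi_\partial(M_\gamma)\neq0$, a contradiction.

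(a) Let $0\neq g\in(x,y)\C[[x,y]]$ be reduced of order $m$, and let $R$ be defined by the $2\times2$ minors of
\[
\begin{pmatrix}x&y&z\\ v&w&g(x,y)\end{pmatrix}.
\]
Then $V\cong(x,y,z)$, and $\hX$ is the hypersurface $u_2s_2=g(u_1s_0,u_1s_1)$ in the total space of $\OO(-1)^2$ over $\PP^2$. Its singularities have the form $u_2s_2=g^*$, where $g^*$ is the total transform of $g$ on the blown-up plane. If $m\geq3$, there is a curve of $A_{m-1}$-singularities, and $R$ is not tame. If $m=2$, the strict transform of $g$ has intersection number two with the exceptional line. So $\frac12\operatorname{div}(g^*)$ is lc by \ref{slc}, and the double cover branched along $g^*$ is slc. Thus $g=y^2+x^k$, for $k\geq2$, gives tame rings of infinite type that are not Gorenstein. They are pairwise nonisomorphic, since the singularities of $\hX$ determine $k$.

(b) For the quotient singularity $\frac13(1,1,2)$ we have $V\cong(x,y,z^2)$. Here $\hX$ is the hypersurface $u_1^2=u_2s_2$ in the total space of $\OO(-1)\oplus\OO(-3)$. So $R$ is tame. In the notation of \ref{plane}, $d=1$ and $\ell(Z)=\ell(h)=0$, so $e(R)=5$.

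(c) For the quotient of $w^2=xy+z^{2k}$ by $(x,y,z,w)\mapsto(-x,-y,-z,w)$, the scheme $\hX$ is $w^2=us_0s_1+u^ks_2^{2k}$. The branch surface has normal crossings or a degenerate cusp at each singular point, so $R$ is tame for every $k\geq1$.

(d) For the cones over the quartic scrolls, $\hX$ has a line of $A_1$-singularities, together with one node in the case of $S(1,3)$. So the completed cones are tame, as the graded cones are by \cite{FM}.
\end{pg}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $R$ be tame. Then $\hX$ is canonical and $R\Gamma(\OO_{\hX})=R$, so $R$ is rational. If $R$ is Gorenstein, then $\hX=X$, and (2) is the stated condition, because the surface $f=0$ has an isolated singularity. If $V$ needs three generators, then $e(R)\leq5$ by Lemma \ref{mult}(a).

Suppose that $V$ needs two generators. Then $E=\PP^1$; let $c$ be the degree of $\cC=\cI/\cI^2$. Again $e(R)$ is the degree of the exceptional divisor of the blow-up of $\cI$. If $\hX$ were generically smooth along $E$, this divisor would be $\PP(\cC)$, and adjunction would give $e(R)=c=1$. So $\hX$ is singular along $E$, and $\cC$ is a bundle of rank three. The divisor is a conic bundle in $\PP(\cC)$, defined by a map $\OO(b)\to\Sym^2\cC$. Adjunction gives $b=c-1$. The discriminant is nonzero, so $3b\leq2c$. Hence $c\le 3$ and $e(R)=2c-b\leq4$.

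The remaining assertions are Examples \ref{examples}(a) and (b).
\end{proof}

\section{Appendix}

We prove two facts of a standard nature that were used above.

Fix a Noether normalization $\C[[z]]\subseteq R$, with $z=z_1,z_2,z_3$. A \emph{family} over a finitely generated $\C$-algebra $B$ is a module over $R\otimes_{\C[[z]]}B[[z]]$ that is finitely generated and projective over $B[[z]]$. Its fibres at closed points are MCM $R$-modules. Families over finitely generated $k_0$-algebras are defined in the same way. Precisely, $R$ is \emph{tame} if for every $r$ there are finitely many families, over algebras of dimension at most one, among whose fibres every indecomposable MCM module of rank $r$ occurs.

\begin{prp}\label{tame}
The ring $R$ is tame if and only if \textup{(T)} holds for some $k_0$.
\end{prp}

\begin{proof}
If $R$ is tame, choose $k_0$ so that all the families are defined over it. Then (T) holds.

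Conversely, assume (T). There is an $m$ such that the sequence $y=z_1^m,z_2^m,z_3^m$ kills $\Ext^1_R(M,-)$ for all MCM modules $M$. For such a sequence, $M$ is determined by $\overline M=M/(y_1^2,y_2^2,y_3^2)M$, and $M$ is indecomposable exactly when $\overline M$ is; see \cite[Chapter 6]{Yo} or \cite[Chapter 15]{LW}. Moreover, $M$ is a summand of a third syzygy of $M/yM$ \cite[Proposition 2.2]{Tak}.

Let $M$ be indecomposable and defined over $K$ as in (T). Then $M/yM$ comes from a module that is free over $B[z]/(y)$, for a finitely generated $k_0$-algebra $B\subseteq K$. A third syzygy of that module is a family $\mathcal X$ over $B$. The summand $M$ is cut out by an idempotent of $\End(\mathcal X)\otimes_{B[[z]]}K[[z]]$. After enlarging $B$, this idempotent is congruent modulo $z$ to an element of $\End(\mathcal X)$, which we may take to be idempotent by completeness. Its image is a family over $B$, and $\dim B\leq1$. The fibres of its extension to $\C$ include all conjugates of $M$ under $\operatorname{Aut}(\C/k_0)$. Modules of finite length fall into countably many conjugacy classes, and hence so do MCM modules. So countably many families suffice.

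Finally, fix the rank. An MCM module is given by matrices over $\C[[z]]$, that is, by countably many complex coefficients. Consider these conditions on the coefficients: the matrices define an $R$-module $M$; the module $\overline M$ is indecomposable; and, for each $j$, it is not the reduction of a fibre of the $j$th family. This is a countable list of constructible conditions with no common solution. Since $\C$ is uncountable and algebraically closed, finitely many of them already have no common solution. So finitely many families suffice.
\end{proof}

\begin{lem}\label{atiyah}
Let $i\colon Y\to W$ be a regular embedding of an integral threefold in a smooth scheme, and let $\mathcal L$ be a line bundle on $Y$. Let $J\in H^0(\omega_Y\otimes\mathcal L)$ be the image of a section $\eta$ of $i^*\Omega^3_W\otimes\mathcal L$. For every torsion-free coherent sheaf $\cA$ on $Y$, the map $J\colon\cA\to\cA\otimes\omega_Y\otimes\mathcal L$ factors through a perfect complex.
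\end{lem}

Here $W$ may be smooth over a power series ring over $\C$, with continuous differentials over $\C$.

\begin{proof}
Let $g$ be the codimension and $\mathcal N$ the conormal bundle. The complex $Li^*i_*\cA$ is perfect, and its lowest cohomology sheaf is $\cA\otimes\wedge^g\mathcal N$, in degree $-g$. The $g$th power of the Atiyah class of $i_*\cA$ is a map $i_*\cA\to i_*\cA\otimes\Omega^g_W[g]$. By adjunction we obtain
\[
\cA\otimes\wedge^g\mathcal N\to Li^*i_*\cA[-g]\to\cA\otimes i^*\Omega^g_W.
\]
The composite is a map of torsion-free sheaves, so it can be computed on an open set where $\cA$ is free. There $i_*\cA$ is resolved by copies of the Koszul complex on local equations $f_1,\dots,f_g$. The Atiyah class is represented by the entrywise differential of the Koszul maps. So the composite is $\pm g!$ times the natural map $f_1\wedge\dots\wedge f_g\mapsto df_1\wedge\dots\wedge df_g$. Now wedge with $\eta$ and twist by $(\wedge^g\mathcal N)^{-1}$. Since $\omega_Y=i^*\omega_W\otimes(\wedge^g\mathcal N)^{-1}$, the result is $\pm g!\,J$.
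\end{proof}

\end{document}
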